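\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\renewcommand\P{\mathbb{P}}
\newcommand\B{\mathcal{B}}
\newcommand\D{\mathcal{D}}

\begin{document}
\title[Non-rationality of five families of Fano hypersurfaces]{Non-rationality of the last five families of Fano threefold hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quasi-smooth hypersurfaces $X_{10}\subset\P(1,1,2,3,5)$, $X_{12}\subset\P(1,2,3,4,5)$, $X_{15}\subset\P(1,2,3,5,7)$, $X_{15}\subset\P(1,3,4,5,7)$ and $X_{14}\subset\P(2,3,4,5,7)$ are never rational. This completes the solution of the rationality problem for quasi-smooth terminal Fano threefold hypersurfaces.
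\end{abstract}
\maketitle

\section{Introduction}
Let $X_d\subset\P(w_0,\ldots,w_4)$ be a well-formed, quasi-smooth complex hypersurface of degree $d$, which is not a linear cone. Those which are Fano threefolds with terminal singularities form 130 families; we number them as in \cite{ACP}. The integer $\iota=\sum w_i-d$ is the \emph{index} of $X_d$.

The 95 families of index 1 consist of birationally rigid, hence non-rational, varieties \cite{CP}. Twenty of the other 35 families consist of rational varieties, and a very general member of each of the remaining 15 is non-rational \cite{O}. For ten of these 15 families non-rationality is known for \emph{every} member, by work of Clemens--Griffiths, Voisin, Grinenko, Okada and Prokhorov; see the surveys \cite{GO} and \cite{DKKW}. The question has remained open (\cite{DKKW}, \S3) for the families 99, 108, 109, 117 and 122, that is,
\begin{gather*}
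X_{10}\subset\P(1,1,2,3,5)\,,\qquad X_{12}\subset\P(1,2,3,4,5)\,,\qquad X_{15}\subset\P(1,2,3,5,7)\,,\\
X_{15}\subset\P(1,3,4,5,7)\,,\qquad X_{14}\subset\P(2,3,4,5,7)\,.
\end{gather*}

\begin{thm*}
No quasi-smooth member of these five families is rational.
\end{thm*}

Together with the earlier results and the list of families (\cite{ACP}, Table 1), this gives:

\begin{cor}
A quasi-smooth terminal Fano threefold hypersurface is rational if and only if $d<2\iota$ and it is not a cubic in $\P^4$.
\end{cor}

The obstruction comes from the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blow-up formula \cite{I}: the local factors of the even quantum cohomology of a rational threefold are no larger than those of a curve. This circle of ideas has been applied to smooth quartics \cite{Ca}, to complete intersections in toric varieties and weighted projective spaces \cite{BGKM}, \cite{CHL}, and to conic bundles \cite{CKPZ}. The formula of \cite{I} concerns smooth varieties, whereas our threefolds are singular. We choose special members in each family, realize a smooth model of them as a complete intersection in a toric variety, and find a local factor of dimension $\geq 4$ by a lattice point count which does not depend on the model. Deformation invariance then takes care of all the other members. We leave open the analogous problem in codimension 2 (see \cite{GO}, Question 75).

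\section{The quantum cohomology of a toric complete intersection}

Let $Z$ be a smooth projective threefold, and $H:=H^{\mathrm{even}}(Z,\C)$. Let $(\phi_\alpha)$ be a homogeneous basis of $H^4\oplus H^6$, and $t=\sum t_\alpha\phi_\alpha$. The structure constants of the big quantum product $\star$ on $H$ at the point $t$ are series $\sum Q^\beta f_\beta(t)$, indexed by the effective classes $\beta\in H_2(Z,\Z)/\mathrm{torsion}$. Each $f_\beta$ is a polynomial, for dimension reasons. These series generate a $\C$-algebra $R_Z$, which is a domain. Choose an algebraically closed field $\Omega\supset R_Z$, and put
\[\ell(Z):=\text{the largest dimension of a local factor of the $\Omega$-algebra }(H\otimes\Omega,\star)\ .\]
This does not depend on the choice of $\Omega$. By the string and divisor equations, the product at a point $\tau=\tau_0+\tau_2+\tau_{\geq4}$ is obtained by the substitution
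\begin{equation}\label{sub}
Q^\beta f_\beta(t)\longmapsto Q^\beta e^{\tau_2\cdot\beta}f_\beta(\tau_{\geq 4})\ .
\end{equation}

\medskip
Let $Y$ be a smooth projective toric variety, with torus $T$ and cocharacter lattice $N_Y$. Let $F_1,\ldots,F_c$ be Laurent polynomials on $T$ such that the functions
\[\varphi_j(v):=-\min\{\langle m,v\rangle\ |\ m \text{ is a monomial of }F_j\}\]
are linear on the cones of the fan of $Y$. Then $F_j$ is a section of the nef line bundle $L_j$ defined by $\varphi_j$. We put
\[N:=N_Y\oplus\Z^c\ ,\qquad \sigma:=\{(v,h)\in N_\R\ |\ h_j\geq\varphi_j(v)\text{ for all }j\}\ ,\qquad\Gamma:=\sigma\cap N\ ,\]
and we assume throughout this section:

\smallskip
(A) \emph{The zero scheme $Z\subset Y$ of $(F_1,\ldots,F_c)$ is a smooth connected threefold of codimension $c$, and the restriction $H^2(Y,\Q)\rightarrow H^2(Z,\Q)$ is surjective.}

(B) \emph{There are a linear form $\lambda$ on $N_\R$ and a basis $e_1,\ldots,e_n\in\Gamma$ of $N_\R$ such that $\lambda\geq1$ on $\Gamma\smallsetminus\{0\}$ and $\lambda(e_i)=1$ for all $i$.}

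\smallskip
Let $\Pi$ be the set of points of $N$ of the form $\sum r_ie_i$ with $0<r_i<1$. Our aim is the inequality $\ell(Z)\geq\#\Pi$.

The cone $\sigma$ is the support of the regular fan of the total space of $\bigoplus L_j^{-1}$. The set $\B$ of primitive generators of the rays of this fan consists of the vectors $(v,\varphi_1(v),\ldots,\varphi_c(v))$, for $v$ a ray generator of $Y$, and of the basis $p_1,\ldots,p_c$ of $\Z^c$. It generates the monoid $\Gamma$, so by (B) it contains the $e_i$. The lattice points in the interior of $\sigma$ are those of $p_1+\ldots+p_c+\Gamma$; they include $\Pi$. We write $\chi^v$ for the element of a monoid algebra corresponding to $v\in\Gamma$.

The first lemma uses a degeneration to the deformed group ring of \cite{BCS}, and the Newton filtration of \cite{Ko}.

\begin{lem}\label{box}
Let $K\supset\C$ be a field, and let $u_b\in K$ $(b\in\B)$ be algebraically independent over $\C$. Let $S$ be the quotient of $K[\Gamma]$ by the elements $\theta_m:=\sum_{b}\langle m,b\rangle u_b\chi^b$ $(m\in N^*)$ and the monomials $\chi^v$ with $\lambda(v)\geq M$. For $M$ large, the $\chi^v$ with $v\in\Pi$ are linearly independent in $S$.
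\end{lem}

\begin{proof}
The statement involves only the subfield $\C(u_b)$, so it is enough to prove it for one choice of $K$ and $(u_b)$.

For a family $h=(h_b)$ of positive rational numbers, consider the concave piecewise linear function
\[\psi_h(v):=\max\Bigl\{\sum h_br_b\ \Big|\ v=\sum r_bb\,,\ r_b\in\R_{\geq0}\Bigr\}\qquad(v\in\sigma)\ .\]
Let $\nu$ be the function obtained when all the $h_b$ equal $1$. Now take $h_{e_i}=1$, and the other $h_b$ general and slightly smaller than $1$. The domains of linearity of $\psi_h$ then form a simplicial fan $\Sigma$. The function $\nu$ is linear on its cones, and its rays are spanned by the elements of a subset $\B'\subset\B$ on which $\nu=1$. We have $\lambda(b)\geq h_b$, with equality only for the $e_i$; hence the cone $\sigma_0$ spanned by the $e_i$ belongs to $\Sigma$. Let $\psi$ be a positive multiple of $\psi_h$ which is integral on $\Gamma$.

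Let $\Bbbk=\C(a_b)_{b\in\B}$ be a purely transcendental extension, and let $R$ be the $\Bbbk[s]$-algebra with basis $x^v:=s^{-\psi(v)}\chi^v$ $(v\in\Gamma)$. It is a normal affine semigroup ring of dimension $n+1$, so it is Cohen--Macaulay by Hochster's theorem. Let $\widehat R$ be its completion at the monomial maximal ideal. We take $K=\Bbbk((s))$, and $u_b$ equal to $a_b$ times a power of $s$, in such a way that
\[\theta_m=\sum_{b\in\B'}\langle m,b\rangle a_bx^b+s\sum_{b\notin\B'}\langle m,b\rangle a_bx^b\ .\]
In $R/(s)$ the product $x^vx^{v'}$ is $x^{v+v'}$ if $v$ and $v'$ lie in a common cone of $\Sigma$, and $0$ otherwise. Thus $\operatorname{Spec}R/(s)$ is a union of affine toric varieties, one for each maximal cone. On each of them the $\theta_m$ span the same space as the $x^b$, for $b\in\B'$ in that cone. Therefore $R/(s,\theta)$ is finite-dimensional. It follows that $s$ and the $\theta_m$, for $m$ in a basis of $N^*$, form a regular sequence in $\widehat R$. Hence $S':=\widehat R/(\theta)$ is a free $\Bbbk[[s]]$-module of finite rank.

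The ring $S'/(s)$ maps onto $\Bbbk[\sigma_0\cap N]/(x^{e_1},\ldots,x^{e_n})$, where the $x^v$ with $v\in\Pi$ are linearly independent. So they are independent over $K$ in $S'[s^{-1}]$.

It remains to see that almost all the $x^v$ vanish in $S'$. Let $\mathfrak a\subset\widehat R$ be the ideal generated by the $x^v$ with $\nu(v)\geq M'$. The function $\nu$ defines a grading of $R/(s)$, for which the $\theta_m$ have degree 1, and $R/(s,\theta)$ vanishes in large degree. Since $\nu$ is superadditive, this gives $\mathfrak a\subset(\theta)+s\mathfrak a$ for $M'$ large. By Nakayama's lemma $\mathfrak aS'=0$. Hence $S'[s^{-1}]$ is a quotient of $S$ for $M$ large.
\end{proof}

We now recall the mirror theorem. For $b\in\B$ define $D_b\in H^2(Y,\Z)$ as follows: $D_{p_j}=-c_1(L_j)$, and the other $D_b$ are the classes of the toric divisors. Fix an ample class $\omega=\sum\omega_bD_b$, with $\omega_b\in\Z$. As above let $\Bbbk=\C(a_b)$ and $K=\Bbbk((s))$. From now on we put
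\[u_b:=a_bs^{\omega_b}\ ,\qquad q^\beta:=\prod_b u_b^{D_b\cdot\beta}\quad(\beta\in H_2(Y,\Z))\ ,\qquad\delta_b:=a_b\frac{\partial}{\partial a_b}\ ,\qquad \xi_b:=\hbar\,\delta_b\ .\]
Let $\D$ be the ring of operators $\sum_{i\geq0}s^iP_i$, where $P_i$ is a polynomial in the $\xi_b$ with coefficients in $\Bbbk[\hbar]$. The \emph{symbol} of an operator is its image in the commutative ring $\D/\hbar\D=\Bbbk[\xi][[s]]$. Consider the series with values in $H^*(Y)$
\[I:=e^{\sum D_b\log a_b/\hbar}\ \sum_{\beta}q^\beta\prod_{b\in\B}\frac{\prod_{l\leq0}(D_b+l\hbar)}{\prod_{l\leq D_b\cdot\beta}(D_b+l\hbar)}\ ;\]
only the effective classes $\beta$ contribute. Let $I_Z$ be the series obtained by replacing, for each $j$, the factor of index $p_j$ with $(-1)^{L_j\cdot\beta}\prod_{l=1}^{L_j\cdot\beta}(c_1(L_j)+l\hbar)$, and restricting to $Z$. If $i:Z\hookrightarrow Y$ is the inclusion, we have term by term
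\begin{equation}\label{serre}
\xi_{p_1}\cdots\xi_{p_c}\,I=(-1)^c\,i_*I_Z\ .
\end{equation}

Since the $L_j$ are nef, $I_Z$ gives a point of the Givental cone of $Z$ (\cite{CCIT}, extending \cite{CoG}). In terms of the quantum connection this says the following.

\smallskip
\noindent\textbf{Mirror theorem.} \emph{There exist $\tau\in sH\otimes\Bbbk[[s]]$ and $\Upsilon\in 1+sH\otimes\Bbbk[\hbar][[s]]$ such that $I_Z$ and $\Upsilon$ have the same annihilator in $\D$. Here $\xi_b$ acts on $H\otimes\Bbbk[\hbar][[s]]$ by $\hbar\delta_b+\gamma_b\star\,$, where $\gamma_b:=i^*D_b+\delta_b\tau$, and $\star$ is the quantum product at $\tau$ with $Q^\beta=(-1)^{\sum L_j\cdot\beta}q^{i_*\beta}$.}

\smallskip
We denote by $B$ the algebra $(H\otimes\Bbbk[[s]],\star)$. By (A) and the hard Lefschetz theorem, the classes $i^*D_b$ generate $H$ under cup product. By Nakayama's lemma the $\gamma_b$ generate $B$.

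\begin{lem}\label{slice}
If $\Pi\neq\varnothing$, the $K$-algebra $B[s^{-1}]$ has a local quotient of dimension $\geq\#\Pi$, with residue field $K$.
\end{lem}

\begin{proof}
We first determine the annihilator of $I$. Let $C\subset\B$ be a primitive collection, that is, a minimal subset which does not span a cone of the regular fan above. Write $\sum_{b\in C}b=\sum n_bb$, where the integers $n_b\geq 0$ are supported on a cone. Then $n_b=0$ for $b\in C$, and this relation defines a nonzero effective class $\beta_C$ on $Y$ (\cite{CLS}, \S6.4). Comparing coefficients, one checks that $I$ is killed by the Gelfand--Kapranov--Zelevinsky operators
\begin{equation}\label{gkz}
\sum_b\langle m,b\rangle\,\xi_b\quad(m\in N^*)\ ,\qquad\prod_{b\in C}\xi_b-q^{\beta_C}\prod_b\prod_{l=0}^{n_b-1}(\xi_b-l\hbar)\ .
\end{equation}
Let $\mathcal J\subset\D$ be the left ideal that they generate. Modulo $s$ they become the usual relations defining $H^*(Y)$. Choose $E_i\in\C[\xi]$ such that the classes $E_i(D)$ form a basis of $H^*(Y)$. By successive approximation, $\D=\mathcal J+\sum\Bbbk[\hbar][[s]]\,E_i$. The series $E_iI$ are linearly independent over $\Bbbk[\hbar][[s]]$, because they are so modulo $s$. Hence the annihilator of $I$ is $\mathcal J$.

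Let $S$ be the ring of Lemma \ref{box}, for the present $u_b$; it is local, with residue field $K$. Consider the homomorphisms
\[\pi_B:\Bbbk[\xi][[s]]\rightarrow B\,,\quad\xi_b\mapsto\gamma_b\ ,\qquad\qquad\pi_S:\Bbbk[\xi][[s]]\rightarrow S\,,\quad\xi_b\mapsto u_b\chi^b\ .\]
The second one is well defined because the $\chi^b$ are nilpotent, and both are surjective after inverting $s$. The symbols of the operators (\ref{gkz}) lie in $\ker\pi_S$; hence so does the symbol of any operator killing $I$.

Let $f\in\ker\pi_B$. We claim that $f$ is the symbol of an operator killing $I_Z$. Choose $E'_i\in\C[\xi]$ such that the classes $E'_i(i^*D)$ form a basis of $H$; then the $E'_i\Upsilon$ form a basis of $H\otimes\Bbbk[\hbar][[s]]$. Let $P\in\D$ have symbol $f$, and write $P\Upsilon=\sum g_iE'_i\Upsilon$. Modulo $\hbar$ we have $P\Upsilon\equiv\pi_B(f)\star\Upsilon=0$, so the $g_i$ are divisible by $\hbar$. Thus $P':=P-\sum g_iE'_i$ has symbol $f$ and kills $\Upsilon$, hence $I_Z$.

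By (\ref{serre}) the operator $P'\xi_{p_1}\cdots\xi_{p_c}$ kills $I$. Therefore $\pi_S(f)$ annihilates $\zeta:=\chi^{p_1+\ldots+p_c}$ in $S$. This proves that $S/\mathrm{Ann}(\zeta)$ is a quotient of $B[s^{-1}]$. Its dimension is that of the ideal $\zeta S$, which contains $\chi^v$ for all $v\in\Pi$. We conclude by Lemma \ref{box}.
\end{proof}

\begin{prop}\label{toric}
Under the assumptions \emph{(A)} and \emph{(B)}, we have $\ell(Z)\geq\#\Pi$.
\end{prop}

\begin{proof}
We must show that the factor given by Lemma \ref{slice} does not split when we move away from $\tau$. Let $\Lambda$ be an algebraic closure of $K$; the derivations $\delta_b$ extend to $\Lambda$. Let $A$ be $H\otimes\Lambda[[t]]$, with the quantum product at $\tau+t$. Then $A/(t)=B\otimes\Lambda$.

The homomorphism $R_Z\rightarrow\Bbbk[t][[s]]\subset\Lambda[[t]]$ given by (\ref{sub}) is injective. Indeed, the coefficient of the lowest power of $s$ in the image of $\sum Q^\beta f_\beta(t)$ is a sum of terms $\pm f_\beta(t)\prod a_b^{D_b\cdot\beta}$, and by (A) distinct classes $\beta$ give distinct monomials in the $a_b$. So $\ell(Z)$ can be computed over an algebraically closed field $\Omega\supset\Lambda[[t]]$.

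The operators $\hbar\delta_b+\gamma_b\star$ and $\hbar\,\partial/\partial t_\alpha+\phi_\alpha\star$ on $A[\hbar]$ commute, since the quantum connection is flat. Denote their symbols by $\xi_b$ and $\eta_\alpha$, and let $\mathfrak b$ be the kernel of the surjection
\[\Lambda[[t]][\xi,\eta]\rightarrow A\ ,\qquad \xi_b\mapsto\gamma_b\,,\quad\eta_\alpha\mapsto\phi_\alpha\ .\]
The ideal $\mathfrak b$ is closed under the Poisson bracket (compare \cite{HMT}). To see this, note that an operator $P$ with symbol in $\mathfrak b$ satisfies $P\cdot1\in\hbar A[\hbar]$. After subtracting $\hbar$ times a suitable operator, we may assume $P\cdot 1\in\hbar^2A[\hbar]$. For two such operators we get $\hbar^{-1}[P,P']\cdot1\in\hbar A[\hbar]$, which is our assertion.

Since the $\gamma_b$ generate $A$, the ideal $\mathfrak b$ contains elements $\eta_\alpha-g_\alpha$ with $g_\alpha\in\Lambda[[t]][\xi]$. The brackets with these elements induce derivations $\partial_\alpha$ of the ring $A$, and the matrix $(\partial_\alpha t_{\alpha'})$ is the identity.

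Now $A$ is a product of complete local rings, each stable under derivations. By Lemma \ref{slice} one of them, say $A_1$, has rank $\geq\#\Pi$ over $\Lambda[[t]]$. By the Nagata--Zariski--Lipman theorem (\cite{M}, Theorem 30.1), the existence of the $\partial_\alpha$ implies that $A_1=A_0[[t]]$ for some subring $A_0\cong A_1/(t)$. The maximal ideal of $A_0$ generates a nilpotent ideal $\mathfrak n$ of $A_1$, and $A_1/(\mathfrak n,t)=\Lambda$. By Nakayama's lemma $A_1=\Lambda[[t]]+\mathfrak n$. Hence $A_1\otimes\Omega$ is local.
\end{proof}

\section{A toric model in each family}

We write $x_i$ for a coordinate of weight $i$, except that $x_0$ has weight 1. In the families 108 and 122 we add a sixth coordinate $y$ of weight 4, and a second equation $G$ which allows us to eliminate it. Its role is to separate the three points of type $\frac12(1,1,1)$, so that (A) can hold; a similar device is used in \cite{JSZ}. In the following table, \emph{each monomial is given a general coefficient}.
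\[
\renewcommand\arraystretch{1.25}
\begin{array}{c|c|l|l}
\text{No.}&d&F&G\\ \hline
99&10&x_5^2+x_2^5+x_3^3x_1+x_1^9x_0+x_0^7x_3&\\
109&15&x_3^5+x_5^3+x_7^2x_1+x_1^{13}x_2+x_2^4x_7&\\
117&15&x_3^5+x_5^3+x_7^2x_1+x_1^{11}x_4+x_4^2x_7&\\
108&12&(x_4^2y+x_4y^2)+x_5^2x_2+x_1^7x_5+x_3^4&x_2^2+x_4+y\\
122&14&(x_2x_4^2y+x_2x_4y^2)+(x_5^2x_4+x_5^2y)+x_3^3x_5+x_7^2&x_2^2+x_4+y
\end{array}
\]
Thus the number $c$ of equations is 1 or 2. Let $F_0$ be $F$ if $c=1$, and the result of eliminating $y$ if $c=2$. Let $X_0$ be the hypersurface $F_0=0$.

Let us check that $X_0$ is quasi-smooth. For $c=1$, the polynomial $F_0$ is a sum of two powers and a loop. Its exponent matrix is invertible, so all its monomials vanish at a critical point. Then one variable of the loop vanishes, and the partial derivatives force the others to vanish in turn. For $c=2$ we have
\[F_0=g+x_5^2x_2+x_1^7x_5+x_3^4\ ,\qquad\text{resp.}\qquad F_0=x_2g+x_5^2l+x_3^3x_5+x_7^2\ ,\]
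where $g$ and $l$ are forms of degree 3 and 1 in $(x_2^2,x_4)$, and $x_2gl$ is reduced. At a critical point we find $x_1=x_3=x_5x_2=0$, resp.\ $x_3=x_7=x_5l=0$. If $x_5\neq0$, the equation $F_0=0$ gives $x_2=x_4=0$, and then $\partial F_0/\partial x_2$, resp.\ $\partial F_0/\partial x_4$, is not zero. So $x_5=0$, and then $x_2=x_4=0$ because $x_2g$ is reduced.

Let $T=(\C^*)^{4+c}/\C^*$ be the torus of the ambient weighted projective space. We view $F_1=F$ and $F_2=G$ as Laurent polynomials on $T$, by dividing each by one of its monomials.

\begin{lem}\label{A}
There is a toric compactification $Y$ of $T$ for which \emph{(A)} holds, and $Z$ is birational to $X_0$.
\end{lem}

\begin{proof}
Let $\Sigma_0$ be the normal fan of the sum of the Newton polytopes of the $F_j$, and let $Y$ be given by a regular projective subdivision of $\Sigma_0$. By Bertini's theorem, $Z$ is smooth and transversal to the orbits of $T$. So it is the closure of $Z\cap T$, which is isomorphic to an open subset of $X_0\smallsetminus\{x_3=0\}$. The class group of $X_0$ has rank 1 by the Lefschetz theorem \cite{D}, hence that of $Z\cap T$ is torsion. Since $H^2(Z,\mathcal O_Z)=H^2(X_0,\mathcal O_{X_0})=0$, the space $H^2(Z,\Q)$ is spanned by the components of $Z\smallsetminus T$.

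It therefore suffices that each toric divisor have irreducible or empty intersection with $Z$. For $v\in N_Y$, let $F^v_j$ be the sum of the terms of $F_j$ on which $v$ is minimal. Call $v$ \emph{good} if the equations $F_j^v=0$ define an irreducible or empty subset of $T$. We need a fan all of whose rays are good.

Consider a sum of monomials with general coefficients, no three of whose exponents are collinear. Its zero locus in a torus is empty if there is one monomial, and irreducible if there are at least three (Bertini). If there are two, it is irreducible unless their ratio is a proper power. In the first three rows of the table no such ratio is a proper power, so every $v$ is good.

Suppose $c=2$. If $G^v$ is a monomial, $v$ is good. There remain three cases.

\smallskip
(i) $G^v=x_4+y$. Each parenthesis of $F$ occurs in $F^v$ entirely or not at all. After eliminating $y$, the monomials of $F^v$ are among
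\[x_4^3,\ x_5^2x_2,\ x_1^7x_5,\ x_3^4\ ,\qquad\text{resp.}\qquad x_2x_4^3,\ x_5^2x_4,\ x_3^3x_5,\ x_7^2\ .\]
No ratio is a proper power, so $v$ is good.

\smallskip
(ii) $G^v=G$. Again each parenthesis occurs entirely or not at all. If none occurs, we eliminate $y$ and conclude as in (i). If $F^v$ is a single parenthesis, the two equations say that $x_4$ and $y$ are given multiples of $x_2^2$, so $v$ is good. Otherwise the ratios of the monomials of $F^v$ include $x_4/y$, and also a monomial involving a variable absent from $G$. These two functions are algebraically independent on the irreducible variety $G=0$, so $v$ is good by Bertini's theorem.

\smallskip
(iii) $G^v=x_2^2+y$, or the symmetric case $G^v=x_2^2+x_4$. In the first case only the second term of each parenthesis can occur in $F^v$. After eliminating $y$, the monomials of $F^v$ are among
\[x_2^4x_4,\ x_5^2x_2,\ x_1^7x_5,\ x_3^4\ ,\qquad\text{resp.}\qquad x_2^5x_4,\ x_5^2x_2^2,\ x_3^3x_5,\ x_7^2\ .\]
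So $v$ is good, except in the family 122 when $F^v=x_5^2y+x_7^2$.

\smallskip
These exceptional $v$ lie in the relative interior of a 3-dimensional cone $\kappa\in\Sigma_0$; the symmetric case gives a cone $\kappa'$. We must subdivide $\Sigma_0$ without creating rays inside $\kappa$ or $\kappa'$. The characters
\[y/x_2^2\,,\quad x_7/(x_2x_5)\,,\qquad r_1=x_4/x_2^2\,,\quad r_2=x_5^2/x_2^5\,,\quad r_3=x_2x_3/x_5\]
form a basis of $N_Y^*$. Viewed as linear forms, the first two vanish on $\kappa$, and $\kappa$ is given in its span by
\[r_1\geq0\ ,\qquad r_1-r_2\geq0\ ,\qquad r_2+3r_3\geq0\ .\]
The point $\varepsilon=(1,0,0)$ lies on the third facet, at lattice distance 1 from each of the first two. It does not belong to $\kappa\cap\kappa'$, which is the first facet.

Perform the star subdivisions at $\varepsilon$ and at the symmetric point of $\kappa'$. Then make the first two facets of $\kappa$ and of $\kappa'$ regular, by star subdivisions at points of these facets. Now $\kappa$ and $\kappa'$ are unions of regular cones, with no interior ray. Finally, the resulting fan has a regular projective subdivision which leaves its regular cones unchanged (\cite{CLS}, Theorem 11.1.9). All the rays of this subdivision are good.
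\end{proof}

We now describe $N$ and $\sigma$. Put $W:=F$ if $c=1$, and $W:=F+pG$ if $c=2$, where $p$ is a new variable of weight $d-4$. Thus $W$ is weighted homogeneous of degree $d$ in $n=3+2c$ variables, which we also denote by $z_1,\ldots,z_n$. It has an isolated critical point: for $c=2$, taking $G$ as a coordinate in place of $y$ and translating $p$ turns $W$ into $F_0+pG$.

The lattice $N^*=N_Y^*\oplus\Z^c$ is identified with the group of Laurent monomials in the $z_i$ whose degree is divisible by $d$. The basis of $\Z^c$ corresponds to the chosen monomials of $F$ and $pG$. Let $\rho\in\Q^n$ be the vector of weights divided by $d$. Then
\[N=\Z^n+\Z\rho\ ,\qquad\sigma=\{v\in\R^n\ |\ \langle m,v\rangle\geq0\text{ for all monomials $m$ of }W\}\ .\]

\begin{lem}\label{B}
Assumption \emph{(B)} holds for $\lambda(v)=\sum v_i$ and the standard basis $(e_i)$ of $\Z^n$.
\end{lem}

\begin{proof}
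Let $v\in\Gamma\smallsetminus\{0\}$ and $\bar v:=v+\rho$. Then $\bar v\equiv k\rho\pmod{\Z^n}$ for some $k$ with $1\leq k\leq d$, and $\langle m,\bar v\rangle\geq1$ for each monomial $m$ of $W$. Let $J$ be the set of indices $i$ with $\bar v_i\leq0$. No monomial of $W$ involves only variables from $J$.

Let $J'\subset J$. Since the critical point of $W$ is isolated, at least $\#J'$ partial derivatives $\partial W/\partial z_j$ are not identically zero on the coordinate subspace $\C^{J'}$. For each of them, $W$ contains a monomial $mz_j$, where $m\neq1$ is a monomial in the variables from $J'$; necessarily $j\notin J$. By Hall's marriage theorem we obtain an injection $i\mapsto i'$ of $J$ into its complement, and monomials $m_iz_{i'}$ of $W$, where $m_i$ is divisible by $z_i$ and involves only variables from $J$. In particular $\bar v_i+\bar v_{i'}\geq1$.

Suppose first $k=1$, so that $v\in\Z^n$ and $J=\{i\ |\ v_i<0\}$. We have $v_i+v_{i'}\geq0$ for $i\in J$, and equality implies $m_i=z_i$. Hence $\lambda(v)$ is an integer $\geq0$. If it is zero, $v$ is supported on the pairs $\{i,i'\}$, and each $z_iz_{i'}$ is a monomial of $W$. The only such monomials are $px_4$ and $py$, so there is exactly one pair. Then $v$ is negative either on $px_2^2$ or on the first monomial of $F$, a contradiction. So $\lambda(v)\geq1$.

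Suppose now $k>1$. Let $\bar v_i^+\in(0,1]$ be congruent to $\bar v_i$ modulo $\Z$. We have $\bar v_i\geq\bar v_i^+$ for $i\notin J$. For $i\in J$ we have $\bar v_i+\bar v_{i'}\geq\bar v_i^++\bar v_{i'}^+$, unless $\bar v_i$ and $\bar v_{i'}$ are both integers, in which case this inequality fails by at most 1. Writing $\{\ \}$ for the fractional part, we get
\[\lambda(\bar v)\ \geq\ \mu(k):=\sum_i\{k\rho_i\}+\Bigl\lceil\tfrac12\,\#\{i\ |\ k\rho_i\in\Z\}\Bigr\rceil\ .\]
Since $\lambda(\rho)=\mu(1)$, it suffices to check that $\mu(k)\geq\mu(1)+1$. The variables $y$ and $p$, of weights $4$ and $d-4$, together contribute 1 to every $\mu(k)$. So we may compute $\mu$ with the five original weights, and we find:
\[
\begin{array}{c|c|l}
\text{No.}&d&d\mu(1);\ d\mu(2),\ldots,d\mu(d)\\ \hline
99&10&12;\ 24,26,28,30,32,24,36,38,30\\
108&12&15;\ 30,33,36,27,30,33,36,39,30,45,36\\
109&15&18;\ 36,39,42,45,48,36,39,42,45,33,51,39,57,45\\
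117&15&20;\ 40,45,35,40,45,35,40,45,50,40,45,35,55,45\\
122&14&21;\ 42,35,42,35,42,35,42,35,42,35,42,49,42
\end{array}
\]
In each row the later entries exceed the first by at least $d$.
\end{proof}

\begin{prop}\label{four}
In each of the five families, $X_0$ is birational to a smooth projective threefold $Z$ with $\ell(Z)\geq4$.
\end{prop}

\begin{proof}
By Lemmas \ref{A} and \ref{B} we can apply Proposition \ref{toric}. For $k\in(\Z/d)^*$, the points $(\{k\rho_i\})_{1\leq i\leq n}$ are distinct elements of $\Pi$. For $d=10,12,14,15$ the group $(\Z/d)^*$ has order $4,4,6,8$ respectively.
\end{proof}

\begin{rem}
The elements of $\Pi$ are the narrow sectors of the Landau--Ginzburg orbifold defined by $F_0$ and $\Z/d$. Their appearance agrees with the Landau--Ginzburg/Fano correspondence of \cite{AS}, which we do not need here.
\end{rem}

\section{Proof of the theorem}

We use the criterion of \cite{KKPY} in the following form; see also \cite{Ca}.

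\begin{lem}\label{inv}
The number $\max(\ell(Z),2)$ is a birational invariant of smooth projective threefolds. It is constant in smooth projective families over a connected base, and equal to $2$ if $Z$ is rational.
\end{lem}

\begin{proof}
Gromov--Witten invariants are invariant under deformation, hence so are $R_Z$ and $\ell(Z)$. We have $\ell(\P^3)=1$, because the small quantum cohomology $\C(Q)[h]/(h^4-Q)$ is already semisimple. By weak factorization \cite{AKMW}, it remains to consider a blow-up $\pi:\widetilde Z\rightarrow Z$ with smooth connected center $C$ of codimension $r\in\{2,3\}$ and exceptional divisor $E$.

Iritani's theorem (\cite{I}, Theorem 1.1 and Corollary 1.2) provides a formal invertible change of variables $\tilde\tau\mapsto(\tau,\varsigma_1,\ldots,\varsigma_{r-1})$ and an isomorphism of algebras
\[(H^*(\widetilde Z),\star_{\tilde\tau})\ \cong\ (H^*(Z),\star_\tau)\times\prod_{j=1}^{r-1}(H^*(C),\star_{\varsigma_j})\]
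over $\mathcal R=\C((\mathfrak q^{-1/(r-1)}))[[Q,\tilde\tau]]$, completed in the graded sense. A curve class $\beta$ of $\widetilde Z$ is represented in $\mathcal R$ by $Q^{\pi_*\beta}\mathfrak q^{-E\cdot\beta}$. These maps respect parity. We set the odd variables equal to zero, keep the even parts of the algebras, and take curve classes modulo torsion. Then $\mathcal R$ is a domain.

The homomorphism $R_{\widetilde Z}\rightarrow\mathcal R$ given by (\ref{sub}) is injective, since $\beta$ is determined by $\pi_*\beta$ and $E\cdot\beta$. So is $R_Z\rightarrow\mathcal R$. Indeed the components of $\tau(\tilde\tau)|_{Q=0}$ have independent differentials, hence are algebraically independent; so the terms of lowest degree in $Q$ of a nonzero element of $R_Z$ do not vanish under (\ref{sub}). Thus both $\ell(\widetilde Z)$ and $\ell(Z)$ can be computed over an algebraically closed field containing $\mathcal R$. Since $\dim H^{\mathrm{even}}(C)\leq2$, we get $\max(\ell(\widetilde Z),2)=\max(\ell(Z),2)$.
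\end{proof}

Fix one of the five families. Its quasi-smooth members form a projective family $\mathcal X\rightarrow U$, where $U$ is a Zariski open subset of the space of equations. Locally $\mathcal X$ is the quotient of a smooth $U$-scheme by a finite cyclic group acting over $U$. Linearizing the stabilizers, we see that $\mathcal X$ is \'etale locally isomorphic over $U$ to a product of $U$ with a quotient singularity. Let $\widetilde{\mathcal X}\rightarrow\mathcal X$ be the functorial resolution of singularities; it is projective and commutes with smooth morphisms (\cite{K}, Theorem 3.36). Then $\widetilde{\mathcal X}\rightarrow U$ is smooth and projective, and its fibers are resolutions of those of $\mathcal X$.

Let $X$ be any quasi-smooth member, and let $\widetilde X$, $\widetilde X_0$ be the resolutions of $X$, $X_0$ obtained in this way. With $Z$ as in Proposition \ref{four}, Lemma \ref{inv} gives
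\[\max(\ell(\widetilde X),2)=\max(\ell(\widetilde X_0),2)=\max(\ell(Z),2)\geq4\ .\]
By the same lemma, $X$ is not rational.\qed

\end{document}
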